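\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{{\cal H}}
\newcommand{\LL}{{\cal L}}
\newcommand{\OO}{{\cal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\KL}[2]{D(#1\,\Vert\,#2)}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bx}{Box}

\begin{document}
\title{A nearly optimal bound for selecting points heavily covered by halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fox, Gromov, Lafforgue, Naor and Pach, extending selection theorems of B\'ar\'any and Pach, proved that if many pairs from a set $P$ of points and a set $\HH$ of halfspaces in $\RR^d$ are incident, then many points are covered by the same many halfspaces. When the incident pairs have density $\eps$, the known methods give $A\subseteq P$ and $B\subseteq\HH$ with $A\subseteq\bigcap B$ and $|A||B|=\Omega_d(\eps^a|P||\HH|)$ for an exponent $a$ linear in $d$. Using tools from information theory, we lower the exponent to $O(\sqrt d\log^2d)$; no exponent below $\sqrt{2d}-2$ is possible. As a consequence, we improve the bounds of the form $N^{2-\Theta(1/d)}$ for Zarankiewicz's problem for points and halfspaces, for the bichromatic closest pair and for the Euclidean minimum spanning tree to $N^{2-\Omega(1/(\sqrt d\log^2d))}$.
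\end{abstract}

\section{Introduction}
This paper concerns an extremal problem on bipartite graphs that grew out of the selection theorems of discrete geometry. Boros and F\"uredi~\cite{BF} and B\'ar\'any~\cite{Bar} showed that for every finite set in $\RR^d$, some point is covered by a positive fraction of the simplices that the set spans. Gromov~\cite{Gro} found a topological proof, and Kr\'al', Mach and Sereni~\cite{KMS} improved his constant by studying graphs that no switching makes sparser. Pach~\cite{Pach} strengthened the conclusion instead: the covering simplices can be chosen to form a complete multipartite hypergraph. While answering a question of Gromov on overlap, Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP} isolated the principle behind such homogeneous selections. We study its basic case, to which every relation between two objects given by one polynomial inequality reduces by linearization.

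Let $P$ be a finite multiset of points and $\HH$ a finite multiset of open or closed halfspaces in $\RR^d$, where $d\ge2$. Their \emph{incidence graph} $G$ joins each point to the halfspaces covering it. The \emph{density} of a subgraph $H\subseteq G$ is $\norm H=|H|/(|P||\HH|)$, where $|H|$ is the number of edges.

\begin{theorem}[\cite{FGLNP,FPS}]\label{th:old}
For every $d$ there are $a,c>0$ such that for all $P$ and $\HH$ in $\RR^d$, there exist $A\subseteq P$ and $B\subseteq\HH$ with $A\subseteq\bigcap B$ and
\begin{equation}\label{eq:sel}
|A||B|\ge c\,\norm G^a\,|P||\HH|.
\end{equation}
\end{theorem}

Let $a_d$ be the infimum of the exponents for which~\eqref{eq:sel} holds with some $c>0$. Fox, Pach and Suk~\cite{FPS} proved that $a_d=O(d)$. If points and hyperplanes are considered instead, linear growth is the truth, as shown by Apfelbaum and Sharir~\cite{AS}. For halfspaces, Matou\v sek's shallow cuttings~\cite{Mat2} replace $d$ by $\lfloor d/2\rfloor$ in bounds of this kind. To our knowledge, no bound sublinear in $d$ has been obtained for arbitrary configurations. Square-root bounds are known under restrictions on the coordinates, for instance in Lovett's work on the log-rank conjecture~\cite{Lov}; see also~\cite{SS}. In the other direction, the constructions of Erickson~\cite{Eri} and Afshani~\cite{Afs} use a quadratic lift and only reach the order $\sqrt d$. Our main result says that these constructions are nearly optimal.

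\begin{theorem}\label{th:main}
For every $d\ge2$, we have $\sqrt{2d}-2\le a_d\le O(\sqrt d\log^2d)$.
\end{theorem}

The upper bound is the new part. It has the following two consequences, in which $c_0>0$ is an absolute constant and $\theta_d=c_0/(\sqrt d\log^2d)$.

\begin{corollary}\label{cor:zar}
If the incidence graph of $N$ points and $N$ halfspaces in $\RR^d$ contains no $K_{k,k}$, then it has $O_{d,k}(N^{2-\theta_d})$ edges.
\end{corollary}

\begin{theorem}\label{th:alg}
Fix $d$. Given $N$ points and $N$ open halfspaces in $\RR^d$, one can decide on a real RAM in time $O(N^{2-\theta_d})$ whether some point lies in some halfspace. The bichromatic closest pair, the diameter and a Euclidean minimum spanning tree of $N$ points in $\RR^d$ can be computed in expected time $O(N^{2-\theta_d})$.
\end{theorem}

For comparison, the bound of Chan and Har-Peled~\cite{CH} for the first problem has exponent $2-2/(\lfloor d/2\rfloor+1)$. The algorithms of Agarwal, Edelsbrunner, Schwarzkopf and Welzl~\cite{AESW} for closest pairs and spanning trees, which date from 1991, have exponent $2-2/(\lceil d/2\rceil+1)+o(1)$. Our bounds improve on these for all sufficiently large $d$.

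All three results follow from a statement about graphs that cannot be improved by restriction. Let $\mu$ and $\lambda$ be the uniform probability measures on $P$ and $\HH$. A nonempty subgraph $H\subseteq G$ is \emph{$a$-spread} if
\[
|H\cap(A\times B)|\le|H|\,\bigl(\mu(A)\lambda(B)\bigr)^{1-1/a}\qquad\text{for all }A\subseteq P,\ B\subseteq\HH .
\]

\begin{theorem}\label{th:spread}
For every $d\ge2$ there are $a=O(\sqrt d\log^2d)$ and $c>0$ such that every incidence graph $G$ in $\RR^d$ with an $a$-spread subgraph satisfies $\norm G\ge c$.
\end{theorem}

To deduce the upper bound in Theorem~\ref{th:main}, choose nonempty $A$ and $B$ maximizing $|G\cap(A\times B)|/(|A||B|)^{1-1/a}$. Then $\mu(A)\lambda(B)\ge\norm G^a$, and the incidence graph of $A$ and $B$ is $a$-spread. Its density is therefore at least $c$, and it remains to apply Theorem~\ref{th:old} to it.

Our proof combines a density increment, in the spirit of Kelley and Meka~\cite{KM}, with the link between hypercontractivity and data processing found by Ahlswede and G\'acs~\cite{AG}. Section~\ref{sec:spread} presents what we need of these. In Section~\ref{sec:first} we prove Theorem~\ref{th:spread} with the weaker exponent $a=2d+2$, by an argument in which $d$ can be replaced by the number of directions where the halfspaces covering a point are degenerate. Section~\ref{sec:improved} shows that there are only about $d/a$ such directions. Corollary~\ref{cor:zar} and Theorem~\ref{th:alg} are derived in Section~\ref{sec:cons}.

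\section{Spread graphs}\label{sec:spread}
Set $n=d+1$. We regard a point as a vector $p\in\RR^n$ with first coordinate $1$, and a halfspace as a linear form $g$. After a small shift of the forms, $g(p)<0$ for the edges of $G$ and $g(p)>0$ for the other pairs.

Until the end of Section~\ref{sec:improved}, $H$ is an $a$-spread subgraph with $a=\alpha+2$, where $\alpha\ge4$ depends only on $d$. A quantity is \emph{bounded}, or $O(1)$, if it is bounded in terms of $d$ and of the parameters fixed before it, independently of $P$, $\HH$ and $H$.

Replace each point and each form by $M$ nearby copies, without changing any sign, so that any $n$ points and any $n$ forms are linearly independent. The blow-up of $H$ is still $a$-spread. Indeed, for functions $\phi$ on $P$ and $\psi$ on $\HH$ with values in $[0,1]$, integrating the definition over the level sets and using concavity bounds the average of $\phi\psi$ over $H$ by $(\int\phi\,d\mu\int\psi\,d\lambda)^{1-1/a}$. We take $M$ as large as needed, and $o(1)$ refers to $M\to\infty$.

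Let $(p,g)$ be a uniformly random edge of $H$. An \emph{environment} $\omega$ consists of $p$ and of finite-valued additional data that are independent of $g$ given $p$. Further random neighbors of $p$ in $H$ are the main example. We write $\pi_0$ for the law of $(\omega,g)$, and $\mu$ also for the law that $\omega$ would have if $p$ were uniform.

Logarithms are natural, $D$ is the Kullback--Leibler divergence and $I$ is the mutual information. We often use the standard inequality
\begin{equation}\label{eq:event}
\pi(E)\log(1/\pi'(E))\le\KL\pi{\pi'}+1 .
\end{equation}

\begin{lemma}\label{lem:hyper}
Let $q=1+1/(\alpha+\frac12)$. For nonnegative functions $\phi$ and $\psi$,
\begin{equation}\label{eq:hyper}
\EE_{\pi_0}\,\phi(\omega)\psi(g)=O\bigl(\norm\phi_{L^q(\mu)}\norm\psi_{L^q(\lambda)}\bigr).
\end{equation}
Every law $\pi$ of $(\omega,g)$, with marginals $\pi_\omega$ and $\pi_g$, satisfies
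\begin{equation}\label{eq:ent}
\KL{\pi_\omega}\mu+\KL{\pi_g}\lambda\le q\,\KL\pi{\pi_0}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
By Jensen's inequality, we may assume in~\eqref{eq:hyper} that $\phi$ depends only on $p$. If both norms are $1$, integration over level sets and Markov's inequality bound the left side by $(\int_0^\infty\min\{1,x^{-q(1-1/a)}\}\,dx)^2$. This is finite since $q(1-1/a)>1$. For~\eqref{eq:ent}, take $\phi^q=d\pi_\omega/d\mu$ and $\psi^q=d\pi_g/d\lambda$ in the inequality $\EE_\pi\log(\phi\psi)\le\KL\pi{\pi_0}+\log\EE_{\pi_0}\phi\psi$.
\end{proof}

The next lemma removes the additive error at the price of a bounded change of measure.

\begin{lemma}\label{lem:opt}
Let $(X,Y)$ be $(\omega,g)$ or $(g,\omega)$. Let $\cal C$ be a compact family of laws that is closed under reweighting by nonnegative functions of $X$, and that contains a law of bounded divergence from $\pi_0$. Then some $\pi\in\cal C$ has bounded divergence from $\pi_0$ and satisfies
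\begin{equation}\label{eq:sdpi}
I(Y;W)\le I(X;W)/\alpha
\end{equation}
for every finite-valued $W$ that is independent of $Y$ given $X$.
\end{lemma}

\begin{proof}
Choose $\pi\in\cal C$ minimizing
\[
\Psi(\pi)=(\alpha+1)\KL\pi{\pi_0}-\alpha\KL{\pi_\omega}\mu-\alpha\KL{\pi_g}\lambda .
\]
Since $\alpha+1>\alpha q$, inequality~\eqref{eq:ent} shows that $\KL\pi{\pi_0}$ is bounded. The conditional laws $\pi_W$ of $(\omega,g)$ given $W$ belong to $\cal C$. By the chain rule,
$0\le\EE\,\Psi(\pi_W)-\Psi(\pi)=I(X;W)-\alpha I(Y;W)$.
\end{proof}

We also need Matou\v sek's partition theorem~\cite{Mat1}. A hyperplane \emph{crosses} a set if it meets the set without containing it. For $r\le m$, every multiset of $m$ points in $\RR^s$ can be split into classes of size between $m/r$ and $4m/r$, each enclosed in a relatively open simplex, so that every hyperplane crosses $O_s(r^{1-1/s})$ of the simplices. For fixed $r$ and $s$, such a partition can be computed in linear time.

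\subsection{Example}\label{ssec:ex}
We prove the lower bound in Theorem~\ref{th:main} using the quadratic lift of~\cite{Eri,Afs}. Let $m$ be the largest integer with $\binom{m+1}2-1\le d$, so $m\ge\sqrt{2d}-2$. Take two large random samples from the unit sphere of $\RR^m$, and join $x$ in the first to $y$ in the second if $|\langle x,y\rangle|\le\eps$. This graph has density $\Theta(\eps)$. It is the incidence graph of the points $xx^T$ and the halfspaces $\{Z:y^TZy\le\eps^2\}$ in the space of symmetric matrices of trace $1$.

Let $A\times B$ be a complete bipartite subgraph with $|A|\ge m$. By John's theorem, there is a centered ellipsoid $E$ with $A\subseteq E$ and $B\subseteq\eps\sqrt m\,E^\circ$. The spherical measure of a centered ellipsoid is at most its volume divided by that of the unit ball. So the two measures have product at most $(\eps\sqrt m)^m$. Since ellipsoids have bounded VC-dimension, the sample frequencies approach these measures uniformly. Letting the samples grow and then $\eps\to0$ yields $a_d\ge m$.

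\section{First bound}\label{sec:first}
We say that $H$ is \emph{$(s,\eta,c)$-separated} if there are an affine surjection $t\colon\RR^d\to\RR^s$, a set $P'\subseteq P$ with $\mu(P')\ge c$, and disjoint sets $Y_1,\dots,Y_K\subseteq\HH$ with the following properties.
\begin{itemize}
\item[(S1)] Each $p\in P'$ has at least $c\norm H|\HH|$ neighbors in $H$ in each $Y_i$.
\item[(S2)] For each vector $v$ in the kernel of the linear part of $t$, the sign of $g(v)$ is constant over $g\in Y_i$ for all but at most $\eta K$ indices $i$.
\end{itemize}
In (S2), a vector of $\RR^d$ is viewed as a vector of $\RR^n$ with first coordinate $0$.

\begin{proposition}\label{prop:first}
Let $1\le s\le\min\{d,\alpha/2\}$. There is $\eta>0$ such that for every $c>0$ there is $c'>0$ with the following property: if $H$ is $(s,\eta,c)$-separated and $M$ is large, then $\norm G\ge c'$.
\end{proposition}

Every spread graph is $(d,0,1/4)$-separated. To see this, let $t$ be the identity, let $Y_1=\HH$, and let $P'$ consist of the points of at least half the average degree. So the proposition already gives Theorem~\ref{th:spread} with $a=2d+2$.

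\begin{proof}
We choose a large $r$, then a large $N$, then a small $\eta$, all depending only on $d$. Suppose that $\norm G$ is sufficiently small in terms of these and of $c$.

Consider the laws obtained by choosing $p\in P'$ with an arbitrary distribution, then $i\in[K]$ uniformly, and then a uniformly random neighbor $g\in Y_i$ of $p$. By (S1), the uniform distribution on $P'$ gives a law of divergence at most $\log(1/c^2)$ from $\pi_0$. We work with the law provided by Lemma~\ref{lem:opt} for $X=p$, and write $\nu$ for the distribution of $p$. The index $i$ is determined by $g$ and is independent of $p$.

By~\eqref{eq:ent}, both marginals have bounded divergence from the uniform measures. So by~\eqref{eq:event}, every hyperplane has $\nu$-measure $o(1)$. For the same reason, a point drawn from $\nu$ independently of $g$ is covered by $g$ with probability $O(1/\log(1/\norm G))$.

Apply the partition theorem to rational approximations of the law of $t(p)$ and pass to a limit. This gives a random \emph{cell} $W$, drawn given $p$, that takes at most $r$ values, each with probability between $1/r$ and $4/r$. Each halfspace of $\RR^s$ \emph{splits} only $O_s(r^{1-1/s})$ cells, in the sense that $t(p)$ can lie on both sides of it given the cell. For a set $S$ of cells, write $\nu(S)$ for the probability that $W\in S$. If $S\ne\emptyset$, let $z_S$ be a centerpoint of the law of $t(p)$ given $W\in S$. Thus every closed halfspace containing $z_S$ has conditional measure at least $1/(s+1)$, and hence measure at least $1/(r(s+1))$.

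Draw $q_1,\dots,q_N$ from $\nu$, independently of everything else, and fix a representative $g_i$ of each $Y_i$. For each $S$, consider the linear program
\[
\text{minimize }g_i(x)\text{ subject to }x\in\conv\{q_1,\dots,q_N\}\text{ and }t(x)=z_S .
\]
If $N$ is large, then with probability close to $1$ all these programs are feasible, by the $\eps$-net theorem for halfspaces. With probability $1-o(1)$, any $s+1$ of the points $t(q_1),\dots,t(q_N),t(p),z_S$ are affinely independent. The optimum is then attained in the relative interior of a simplex $\tau_S$ spanned by $s+1$ of the $q_l$. For a point $p'$, let $v_S(p')$ be $p'$ minus the point of the affine hull of $\tau_S$ that has the same image under $t$.

If $g_i(v_S(p))<0$, then adding $p$ to the sample strictly lowers the optimum. Among $N+1$ points, at most $s+1$ have the property that their deletion raises the optimum. Since $p,q_1,\dots,q_N$ are exchangeable and independent of $i$, this event has probability at most $(s+1)/(N+1)$. (This is the sampling lemma; see~\cite{GW}.) Next, there are at most $\binom N{s+1}$ candidates for $v_S(p)$, and they do not depend on $i$. By (S2), the probability that $g$ and $g_i$ differ in sign on one of them is at most $\eta\binom N{s+1}$. By the choice of the constants, with probability at least $3/4$ all the simplices $\tau_S$ exist and
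\begin{equation}\label{eq:good}
g(q_l)>0\ \text{ for all }l,\qquad g(v_S(p))\ge0\ \text{ for all }S .
\end{equation}

We now define a set $\Sigma$ of cells that depends only on $g$ and the sample. It is empty unless all the $\tau_S$ exist and $g(q_l)>0$ for all $l$. In that case, it consists of the cells that can be assigned to a point $p'$ with $g(p')<0$ and $g(v_S(p'))\ge0$ for all $S$. We call such a point a \emph{witness}. By~\eqref{eq:good}, $W\in\Sigma$ with probability at least $3/4$.

We claim that $\nu(\Sigma)=O_s(r^{-1/s})$ always holds; the argument is adapted from Matou\v sek and Wagner~\cite{MW}. Suppose that $\Sigma\ne\emptyset$. Let $\ell$ be the affine function on $\RR^s$ for which $\ell\circ t$ agrees with $g$ on $\tau_\Sigma$. Then $\ell(z_\Sigma)>0$, since $g$ is positive on $\tau_\Sigma$. Every witness satisfies
\[
\ell(t(p'))=g(p')-g(v_\Sigma(p'))<0 .
\]
So each cell of $\Sigma$ that meets the halfspace $\{\ell\ge0\}$ is split by it. This halfspace contains $z_\Sigma$, hence $\nu(\Sigma)/(s+1)\le(4/r)\cdot O_s(r^{1-1/s})$, as claimed.

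The sample is independent of $(g,W)$, so~\eqref{eq:event} gives
\[
I(g;W)=I(g,q_1,\dots,q_N;W)\ge\frac3{4s}\log r-O_s(1).
\]
On the other hand, \eqref{eq:sdpi} gives $I(g;W)\le(\log r)/\alpha\le(\log r)/(2s)$. For large $r$, this is a contradiction.
\end{proof}

\section{Improved bound}\label{sec:improved}
Put
\[
T=\lceil10\log n\rceil,\qquad L=80T^2\log n,\qquad w=Ln(1+\log n)/\alpha,
\]
and let $\alpha=C\sqrt n\log^2n$. The absolute constant $C$ is chosen so large that $w\le\min\{\alpha/2,n/4\}$. Let $s=\max\{1,\lfloor w\rfloor\}$. By Proposition~\ref{prop:first}, Theorem~\ref{th:spread} follows from the next statement.

\begin{proposition}\label{prop:sep}
For every $\eta>0$ there is $c>0$, depending only on $d$ and $\eta$, such that $H$ is $(s,\eta,c)$-separated when $M$ is large.
\end{proposition}

We first introduce a way to measure how much cancellation occurs in $g(v)$. A \emph{list} is a finite spanning set $\LL$ of nonzero vectors of $\RR^n$. Define
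\[
\Bx(g)=\{g':|g'(\ell)|\le|g(\ell)|\text{ for all }\ell\in\LL\},\qquad
\norm v_g=\max_{g'\in\Bx(g)}|g'(v)| .
\]
Then $|g(v)|\le\norm v_g\le\sum|c_\ell\, g(\ell)|$ whenever $v=\sum c_\ell\,\ell$. Enlarging the list can only decrease $\norm v_g$.

If the list has bounded size, then with probability $1-o(1)$ no $g(\ell)$ vanishes. In that case, choose $n$ of the vectors $\ell/g(\ell)$ with the largest absolute determinant, and let $o_1,\dots,o_n$ be the dual basis. We call it the \emph{frame} of $g$. By Cramer's rule,
\begin{equation}\label{eq:frame}
o_1,\dots,o_n\in\Bx(g)\subseteq\textstyle\sum_l[-1,1]\,o_l,\qquad g=\sum_lo_l .
\end{equation}
Each $o_l$ is a multiple of a form from a set $\OO(\LL)$ of bounded size.

The following lemma says that cancellation cannot occur on the whole of a large subspace.

\begin{lemma}\label{lem:one}
Let $V\subseteq\RR^n$ be a subspace of dimension $m$, let $F=F(\omega)$ be a subspace of $V$, and let $\kappa>0$. There are a list of bounded size and, for each $\omega$, a bounded number of nonzero \emph{candidates} in $F(\omega)$, such that with probability at least $1-\kappa$, either $\dim F\le Lm/\alpha$ or some candidate $v$ satisfies $\norm v_g\le15n\,|g(v)|$.
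\end{lemma}

\begin{proof}
Start with any basis as the list and with no candidates. Suppose that the event $\cal E$ on which the conclusion fails has probability more than $\kappa$. We add at most $n$ vectors to the list and at most $n$ candidates for each $\omega$, so that the probability of $\cal E$ drops by a positive constant. Repeating this step proves the lemma.

Apply Lemma~\ref{lem:opt} with $X=g$ to the family of all laws supported on $\cal E$, and work with the resulting law $\pi$. Among the nonzero subspaces $V'\subseteq V$ that maximize $\gamma=\EE\dim(F\cap V')/\dim V'$, choose one of least dimension. Then $\gamma\ge L/\alpha$ and $\gamma\ge1/n$.

We use the following theorem of Bennett, Carbery, Christ and Tao~\cite[Theorem~7.1]{BCCT}, which extends Forster's isotropic position~\cite{For}. Let $F'$ be a finite-valued random subspace of $V'$ such that $\EE\dim(F'\cap U)<\gamma\dim U$ for all nonzero proper subspaces $U$, with equality for $U=V'$. Then for some inner product on $V'$, the orthogonal projection $\Pi$ onto $F'$ satisfies $\EE\,\Pi=\gamma\,\mathrm{Id}$. We apply this to $F'=F\cap V'$. Identify $V'$ with its dual and write $g|_{V'}=\rho u$, where $\rho\ge0$ and $u=u(g)$ is a unit vector. We claim that
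\begin{equation}\label{eq:claim}
\EE|\Pi u|^2>\gamma/100 .
\end{equation}

Suppose not. We construct finite-valued random unit vectors $u_0,\dots,u_T$, each independent of $\omega$ given $g$. They remain nearly orthogonal to $F'$, while the information that they carry decays. Write $e_j=\EE|\Pi u_j|^2$. Let $u_0$ be the point nearest to $u$ in a $(\sqrt\gamma/20)$-net of the sphere of size at most $(60n)^n$. Then $e_0\le\gamma/40$ and $I(g;u_0)\le n\log(60n)$.

Let $J=\lfloor\alpha/2\rfloor$. Given $u_j$, draw fresh independent samples $\omega_1,\dots,\omega_J$ from the law of $\omega$ given $u_j$, and let $\Pi_1,\dots,\Pi_J$ be their projections. As in the matrix multiplicative weights method~\cite{TRW}, put
\[
S_l=\Pi_1+\dots+\Pi_l,\qquad R_l=e^{-S_{l-1}/T}/\tr e^{-S_{l-1}/T}.
\]
Choose $l\in[J]$ uniformly. Let $u_{j+1}$ be a vector of an orthonormal eigenbasis of $R_l$, chosen with probability equal to its eigenvalue.

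The Golden--Thompson inequality gives
\[
\tr e^{-S_l/T}\le\bigl(1-(1-e^{-1/T})\tr(R_l\Pi_l)\bigr)\tr e^{-S_{l-1}/T}.
\]
Moreover, $\tr e^{-S_J/T}\ge e^{-\langle u_j,S_Ju_j\rangle/T}$. Hence
\[
\sum_l\tr(R_l\Pi_l)\le(1+1/T)\bigl(\langle u_j,S_Ju_j\rangle+T\log n\bigr).
\]
Given $u_j$, both $\Pi$ and $\Pi_l$ are independent of $R_l$, and they have the same law. Taking expectations, we obtain $e_{j+1}\le(1+1/T)(e_j+T\log n/J)$. Since $T^2\log n/J\le L/(20\alpha)\le\gamma/20$, it follows that
\[
e_T\le e\,(\gamma/40+\gamma/20)<\gamma/4 .
\]
If $\Pi$ and $u_T$ were independent, the expectation would be $\gamma$. So Pinsker's inequality gives $I(\omega;u_T)\ge\gamma^2\ge n^{-2}$.

On the other hand, data processing, the conditional independence of the $\omega_l$, and~\eqref{eq:sdpi} give
\[
I(g;u_{j+1})\le I(u_j;\omega_1,\dots,\omega_J)\le J\,I(u_j;\omega)\le\tfrac12I(g;u_j).
\]
Therefore $I(\omega;u_T)\le I(g;u_T)\le2^{-T}n\log(60n)<n^{-2}$. This contradiction proves~\eqref{eq:claim}.

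Add an orthonormal basis of $V'$ to the list, and an orthonormal basis of $F'(\omega)$ to the candidates. By~\eqref{eq:claim}, $|\Pi u|^2\ge1/(200n)$ with $\pi$-probability at least $1/(200n)$. In that case some new candidate $v$ satisfies $|g(v)|\ge\rho/(15n)$, while $\norm v_g\le\rho$. By~\eqref{eq:event}, this part of $\cal E$ has $\pi_0$-probability bounded away from zero, and the conclusion of the lemma now holds on it.
\end{proof}

The directions of cancellation could depend on $g$. We next show that any number of neighbors of $p$ have few such directions in total.

\begin{lemma}\label{lem:many}
For every $k$ there is $C_k=C_k(n)\ge1$, nondecreasing in $k$, with the following property. Let $|\cdot|$ be a Euclidean norm on $\RR^n$ that depends on $\omega$, and let $\kappa>0$. Let $g_1,\dots,g_k$ be random neighbors of $p$ that are independent given $\omega$. There is a list of bounded size such that, with probability at least $1-\kappa$, some subspace $F\subseteq\RR^n$ of codimension at most $\sum_{j\le\min\{k,n\}}Ln/(j\alpha)\le w$ satisfies
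\[
\norm v_{g_i}\le C_k|g_i||v|\qquad\text{for all }v\in F\text{ and }i\in[k].
\]
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Take a list $\LL_0$ for the case $k-1$ with a sufficiently small failure probability. For each $b\in[k]$, let $F_b$ be a subspace that works for the $g_i$ with $i\ne b$. We choose it as a function of the environment $\omega_b=(\omega,(g_i)_{i\ne b})$. Rescale so that $|g_i|=1$ for all $i$.

Among the $kn$ forms in the frames of $g_1,\dots,g_k$ with respect to $\LL_0$, choose a basis with the largest absolute determinant. Some index $b$ contributes $m\le n/k$ of its members. Let $\Lambda v$ be the vector on which these $m$ forms take the same values as on $v$, and on which the other basis forms vanish. The range of $\Lambda$ has dimension $m$. Since $\OO(\LL_0)$ has bounded size, there are boundedly many possibilities for $(b,\Lambda)$.

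For $v\in F_b$, every basis form is at most $C_{k-1}|v|$ in absolute value on $v-\Lambda v$. Every form in the frame of $g_b$ is a combination of the basis forms with coefficients in $[-1,1]$. So~\eqref{eq:frame} gives
\begin{equation}\label{eq:rest}
\norm{v-\Lambda v}_{g_b}\le n^2C_{k-1}|v|\qquad(v\in F_b).
\end{equation}
This remains true for all larger lists.

Now fix any one of the possible pairs $(b,\Lambda)$. We enlarge the list so that, except with arbitrarily small probability, there are orthonormal $v_1,\dots,v_h\in F_b$ with
\begin{equation}\label{eq:vs}
h\ge\dim F_b-Lm/\alpha\qquad\text{and}\qquad\norm{\Lambda v_l}_{g_b}\le15n\,|g_b(\Lambda v_l)|\ \text{ for all }l.
\end{equation}
The $v_l$ are found one at a time, each among boundedly many candidates that depend only on $\omega_b$. For each possible choice of the previous vectors, let $E$ be their orthogonal complement in $F_b$. If $\Lambda$ is not injective on $E$, a unit vector in its kernel serves. Otherwise, we apply Lemma~\ref{lem:one} to $\Lambda E$ with the environment $\omega_b$, and pull the candidates back to unit vectors of $E$. A union bound over the boundedly many applications shows that the process continues until $\dim E\le Lm/\alpha$.

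Do this for all pairs $(b,\Lambda)$, and consider the pair that actually occurs. By~\eqref{eq:rest} and~\eqref{eq:vs},
\[
\norm{v_l}_{g_b}\le n^2C_{k-1}+15n(1+n^2C_{k-1}).
\]
So the span $F$ of the $v_l$ has the required property, with a constant depending only on $n$ and $k$. Its codimension in $F_b$ is at most $Lm/\alpha\le Ln/(k\alpha)$, and it is $0$ if $k>n$.
\end{proof}

Finally, we need stretched sequences, as in the stretched diagonal of Bukh, Matou\v sek and Nivasch~\cite{BMN}. Their unavoidability is due to P\'or~\cite{Por}; we include a proof of the version that we use.

\begin{lemma}\label{lem:ramsey}
For all $k$ and $R$, every sufficiently long sequence of forms, any $n$ of which are independent, has a subsequence $f_1,\dots,f_{n-1},g_1,\dots,g_k,h_1,\dots,h_{n-1}$ with the following property. For a suitable common sign, the vectors $\xi_1,\dots,\xi_n$ defined by
\[
g(\xi_j)=\pm\det(f_1,\dots,f_{j-1},g,h_j,\dots,h_{n-1})
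\]
form a basis, all $g_i(\xi_j)$ are positive, and each ratio $g_i(\xi_{j+1})/g_i(\xi_j)$ grows by a factor larger than $R$ when $i$ increases by one.
\end{lemma}

\begin{proof}
By Ramsey's theorem, we may assume that all increasing $n$-tuples have determinants of the same sign, say positive. Put $[x,y]=\det(f_1,\dots,f_{j-1},x,y,h_{j+1},\dots,h_{n-1})$. The growth factor of the $j$th ratio from $g$ to $g'$ is
\[
\frac{[f_j,g']\,[g,h_j]}{[f_j,g]\,[g',h_j]},
\]
which is a function of an increasing $(n+2)$-tuple. We may also assume that, for each $j$, it exceeds $R$ either for all such tuples or for none.

The second case is impossible. Fix the first $j-1$ and the last $n-1-j$ terms. Modulo these, the other terms correspond to real numbers $z_1<\dots<z_m$, and the factor is their cross-ratio. By symmetry, suppose that a shortest gap lies in the first half. Taking its endpoints for $f_j$ and $g$, and the last two numbers for $g'$ and $h_j$, gives a cross-ratio of at least $m/2-2$.

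The $\xi_j$ form a basis because $\xi_j$ is annihilated by $f_1,\dots,f_{j-1}$, and not by $f_j$ if $j<n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Put $K=\lceil n^2/\eta\rceil+n^2$, $k=3K(4n^2)^n$, $Q=4n^{5/2}C_k$ and $R=2n^2Q^2$. Draw $p$ from the marginal of $\pi_0$, and then draw independently enough random neighbors of $p$ to apply Lemma~\ref{lem:ramsey}. They are distinct with probability $1-o(1)$.

Below we invoke Lemma~\ref{lem:many} for some terms of this sample, with a norm defined by other terms. There are boundedly many ways to choose the positions of all these terms. So we can fix one list $\LL$ of bounded size for which, with probability at least $3/4$, every such invocation succeeds and all frames exist.

\emph{Step 1: replacing most $\xi_j$ by fixed vectors.} The hyperplanes $\ker o$ with $o\in\OO(\LL)$ cut $\RR^n$ into pointed cones. Let $\LL'$ consist of one generator of each of their extreme rays, together with its negative. This set has bounded size.

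Take the subsequence given by Lemma~\ref{lem:ramsey}. Say that $j$ is \emph{visible} on $I\subseteq[k]$ if, for some $\ell\in\LL'$, the numbers $g_i(\ell)/g_i(\xi_j)$ with $i\in I$ are positive and within a factor $Q$ of each other. Suppose that $|I|\ge4n^2$ and that more than $w$ indices $j$ are not visible on $I$. We show that one of them is visible on a subset of size at least $|I|/(4n^2)$.

Choose $n-1$ separators in $I$ that split the rest of $I$ into $n$ consecutive parts, each of size at least $|I|/(2n)$. Rescale the $\xi_j$ by positive factors so that the $j$th separator takes equal values on $\xi_j$ and $\xi_{j+1}$, and declare them orthonormal. For $i$ in the $j$th part, $g_i(\xi_l)\le g_i(\xi_j)/R$ for all $l\ne j$. In particular, $|g_i|\le2g_i(\xi_j)$.

Apply Lemma~\ref{lem:many} to this norm and to the $g_i$ in the $n$ parts. The resulting subspace contains a unit vector $v$ in the span of the $\xi_j$ that are not visible. Let $j$ be the index of its largest coordinate in absolute value. For $i$ in the $j$th part,
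\[
\frac{g_i(\xi_j)}{2\sqrt n}\le|g_i(v)|\le\norm v_{g_i}\le2C_k\,g_i(\xi_j).
\]
By Carath\'eodory's theorem, $v$ is a sum of at most $n$ vectors $v_l$ on the extreme rays of a cone containing it. So $\sum_l|o(v_l)|=|o(v)|$ for all $o\in\OO(\LL)$, and~\eqref{eq:frame} gives $\sum_l|g_i(v_l)|\le n\norm v_{g_i}$. Also, for each $i$, some $l$ satisfies $|g_i(v_l)|\ge|g_i(v)|/n$. The same $l$ and the same sign of $g_i(v_l)$ occur for a $1/(2n)$ fraction of the $j$th part. On this subset, $j$ is visible.

After at most $n$ rounds, at least $m=n-\lfloor w\rfloor\ge2$ indices are visible on a set of size $3K$. Thus there are $\ell_1,\dots,\ell_m\in\LL'$ and sample terms, renamed $g_1,\dots,g_{3K}$, such that all $g_i(\ell_j)$ are positive and each ratio $g_i(\ell_{j+1})/g_i(\ell_j)$ grows with $i$ by a factor of at least $R/Q^2=2n^2$.

\emph{Step 2: fixed thresholds.} Let $\chi$ be a real function on $\HH$. Choose at most $M'$ thresholds so that each complementary open interval contains $\chi(g)$ for at most a $1/M'$ fraction of $\HH$. Let $g$ and $g'$ be two terms of the sample. Sum~\eqref{eq:hyper} over the intervals, with the environment $(p,g')$, and use H\"older's inequality. This shows that $\chi(g)$ and $\chi(g')$ lie in the same open interval with probability $O(M'^{\,1-2/q})$, which tends to zero as $M'$ grows.

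Apply this to all functions $g(\ell')/g(\ell)$ with $\ell,\ell'\in\LL'$. We get a fixed set of thresholds of bounded size such that, with probability at least $3/4$, a threshold lies weakly between the values of any of these functions at any two terms of the sample.

Suppose that both events of probability $3/4$ occur. Let $\sigma_{ij}$ be a threshold between the values of $g(\ell_{j+1})/g(\ell_j)$ at $g_{3i-2}$ and $g_{3i-1}$. Let $\sigma'_{ij}$ be one between its values at $g_{3i-1}$ and $g_{3i}$. Then $\sigma_{i+1,j}\ge2n^2\sigma'_{ij}$, and $g_{3i-1}$ belongs to
\[
Y_i=\{g\in\HH:\ g(\ell_j)>0\text{ for }j\le m,\ \ \sigma_{ij}\le g(\ell_{j+1})/g(\ell_j)\le\sigma'_{ij}\text{ for }j<m\}.
\]
There are boundedly many choices for the vectors, the thresholds and the positions in the sample. Fix a choice that occurs with probability at least a constant $c_1>0$. The sets $Y_1,\dots,Y_K$ are now fixed and disjoint.

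\emph{Step 3: verification.} With probability at least $c_1/2$, the point $p$ has at least a $c_1/2$ fraction of its neighbors in each $Y_i$. Points of degree less than $c_1\norm H|\HH|/4$ have total probability at most $c_1/4$. The remaining points form a set $P'$ that is incident with a $c_1/4$ fraction of the edges of $H$. As $H$ is spread, $\mu(P')\ge(c_1/4)^2$. So (S1) holds with $c=c_1^2/16$.

Let $v=\sum x_j\ell_j$, where the $x_j$ are not all zero. Consider $j<j'$ with $x_jx_{j'}\ne0$. The thresholds confine $|x_{j'}g(\ell_{j'})/(x_jg(\ell_j))|$ to an interval on each $Y_i$, and at most one of these $K$ intervals meets $[1/n,n]$. Hence, for all but at most $n^2\le\eta K$ indices $i$, one fixed term of $\sum x_jg(\ell_j)$ is more than $n$ times larger than every other term throughout $Y_i$. On these sets, $g(v)$ has a constant nonzero sign. Since $K>n^2$, this also shows that the $\ell_j$ are independent.

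The span of the $\ell_j$ thus contains a subspace of dimension $d-s$ whose vectors have first coordinate $0$. Taking for $t$ a projection along this subspace gives (S2).
\end{proof}

\section{Consequences}\label{sec:cons}
Let $a$ be the exponent in Theorem~\ref{th:spread}.

\begin{proof}[Proof of Corollary~\ref{cor:zar}]
Group the vertices on each side by the dyadic range of their degrees. Some pair of groups $P'$ and $\HH'$ spans $\Omega(|G|/\log^2N)$ edges; let $\eps$ be its density and let $m=\min\{|P'|,|\HH'|\}$. All degrees in these groups are at most $2|G|/m$. So every complete bipartite subgraph between them has at most $2k|G|/m$ edges. By~\eqref{eq:sel}, there is one with $\Omega(\eps^{a-1}|G|/\log^2N)$ edges. Hence $\eps^{a-1}=O(k\log^2N/m)$. The two groups span at most $\eps mN$ edges, and so $|G|=O(N^{2-1/a})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}]
Scale each form so that a coefficient of largest absolute value is $\pm1$. After splitting the forms into $2n$ groups, we may regard them as points of a $d$-dimensional affine space. Fix a large constant $r$ and put $\beta=1-1/(a+1)$.

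A subproblem consists of a set $A$ of points and a set $B$ of forms, and its \emph{area} is $|A||B|$. If the area is at most $N$, or one side has fewer than $r$ elements, we test all pairs in time $O(N)$. Otherwise, we apply the partition theorem to both $A$ and $B$, with bounded simplices. We choose a representative of each class, test all pairs of representatives, and stop if we find an incidence.

Call a pair of classes \emph{suspect} if $g(p)<0$ for a vertex $p$ of the first simplex and a vertex $g$ of the second. Other pairs contain no incidence. For a suspect pair, either the representative form crosses the first simplex, or the hyperplane dual to a vertex of the first simplex crosses the second. So the suspect pairs have density $O(r^{-1/d})$. They form the union of $n^2$ incidence graphs on the classes, one for each way of selecting a numbered vertex on both sides.

We cover each of these graphs $G'$ greedily by rectangles, that is, by products of sets of classes. Let $H$ be the set of its uncovered edges. Choose a rectangle maximizing $e/\phi^{1-1/a}$, where $e$ is the number of edges of $H$ in it and $\phi$ is the fraction of all pairs of classes that it contains. The restriction of $H$ to the rectangle is $a$-spread. By Theorem~\ref{th:spread}, $G'$ has density at least $c$ there, so $\phi=O(r^{-1/d})$. Also $\phi^{1-1/a}\le e/|H|$, so the sum of $\phi^{1-1/a}$ over all chosen rectangles is $O(\log r)$. Consequently, $\sum\phi^\beta$ tends to zero as $r$ grows. The cover is found in constant time, and we recurse on its rectangles.

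If $r$ is large, the $\beta$th powers of the areas of the children sum to at most half of that of their parent. So the sum over all subproblems is at most $2N^{2\beta}$, and at most $2N^\beta$ subproblems have area more than $N$. Each has a bounded number of children, and each subproblem takes time $O(N)$. The total time is $O(N^{2-1/(a+1)})$.

Deciding whether some red--blue pair is at distance less than a given value, or more than a given value, is an instance of this problem in $\RR^{d+1}$ by the lift to the paraboloid. Chan's randomized technique~\cite{Chan} turns these decision procedures into algorithms for the bichromatic closest pair and the diameter with the same expected running time. Finally, by~\cite{AESW}, a bound $O(N^x)$ with $x>1$ for the bichromatic closest pair gives the same bound for the Euclidean minimum spanning tree.
\end{proof}

\section{Conclusion}
We have determined $a_d$ only up to a factor $O(\log^2d)$, and we do not know whether $a_d=O(\sqrt d)$. The logarithms come from the compression in Lemma~\ref{lem:one} and from the harmonic sum in Lemma~\ref{lem:many}. The constants depending on $d$ are very large because of Ramsey's theorem, and our results give nothing new in small dimensions.

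Theorem~\ref{th:main} also shows that the quadratic lift cannot be made much more economical. The graph of Section~\ref{ssec:ex} is defined by two linear inequalities in $\RR^m$, yet representing it by points and halfspaces requires dimension $\Omega(m^2/\log^4m)$ for small $\eps$ and large samples. Likewise, a nonnegative matrix of rank $d$ with an $\eps$-fraction of zero entries has an all-zero submatrix containing an $\Omega_d(\eps^{O(\sqrt d\log^2d)})$ fraction of all entries. This applies to the incidences between the vertices and the faces of a $d$-polytope.

The same lift underlies the recent lower bound of Bhore, Browne and Zheng~\cite{BBZ} for weak $\eps$-nets, whose exponent is of order $\sqrt d$. Weak nets are the main application of B\'ar\'any's theorem, and it would be interesting to know whether they admit an upper bound with a similar exponent. Our argument does not give one, since Proposition~\ref{prop:first} uses that each set is cut off by a halfspace containing few points.

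\end{document}
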